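\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\title{On a construction of scalar-flat K\"ahler surfaces with circle action}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\ol}{\overline}
\newcommand{\ra}{\rightarrow}
\newcommand{\ve}{\varepsilon}
\newcommand{\area}{\operatorname{area}}
\newcommand{\proofend}{\hfill$\square$}
\newcommand{\vsp}{\vspace{3mm}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{rmk}[prop]{Remark}

\begin{document}

\maketitle

\begin{abstract}
We determine which K\"ahler classes contain a scalar-flat metric, on the equivariant blow-ups of ruled surfaces $\mathbf P(\mathscr L\oplus\mathscr O)$ and on the resolutions of $\mathbf C^2/\Gamma$ to which the scalar action lifts.
The answer is given by one explicit piecewise quadratic function.
In particular, there are K\"ahler classes on a blow-up of $\mathbf C^2$ which contain no ALE scalar-flat K\"ahler metric.
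\end{abstract}

\section{Introduction}
This paper concerns the problem of deciding which K\"ahler classes on a compact or ALE surface contain a scalar-flat metric.
For compact surfaces with a \emph{semi-free} circle action, the problem was solved by LeBrun \cite{L2} and LeBrun--Singer \cite{LS}.
Beyond this case there are gluing constructions near the boundary of the K\"ahler cone \cite{KLP,RS}, and general criteria \cite{CC,BJ,DZ} which require testing infinitely many potentials or degenerations.
For ALE surfaces, every class is realized in the hyperk\"ahler case \cite{K}, in the toric case \cite{J,CS,AS}, and for several families of minimal surfaces \cite{HV}.
Some classes are realized on each minimal resolution \cite{LV}; for uniqueness see \cite{Y}.
As far as we know, no ALE K\"ahler class without a scalar-flat metric has been found.

Our aim is to solve the problem for circle actions with arbitrary isotropy, in both settings, when the extrema of the moment map are curves.
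From the isotropy subgroups and the areas of the invariant curves we form a piecewise quadratic function $A(z)$.
An ALE class contains a scalar-flat metric if and only if $A$ is positive.
For a compact surface one has only to add the vanishing of the total scalar curvature and of the Futaki invariant of the action (Theorem \ref{thm-main}).
Positivity is automatic for irrational surfaces, so semi-freeness can be dropped there.
But it can fail on an iterated blow-up of $\mathbf C^2$, so not every ALE K\"ahler class contains a scalar-flat metric (Theorem \ref{thm-no}).

The plan resembles Honda's construction \cite{H} of the twistor spaces of Joyce metrics.
There a space with a torus action of complexity one is rebuilt as a fibration over its quotient curve.
All the information sits in finitely many reducible fibers, and the isotropy subgroups dictate how each of them enters the equations.
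Here we consider a surface with $\mathbf C^*$-action, and we use a Joyce metric as the model along each reducible fiber.

The main difference is that our equation, the $SU(\infty)$ Toda equation, is not algebraic, and no twistor space appears in the proof.
In the semi-free case this equation has an explicit solution.
In general one has to solve it with cone singularities whose angles jump at the isolated fixed points, and the Joyce models serve as barriers.
A Dirichlet problem for the Toda equation without such singularities was studied by Li and Liu \cite{LL}, from whom we also borrow the device of adding variables at a fixed curve.
Our comparison principle is the familiar $L^1$ argument with Kato's inequality, and Lemma \ref{lemma-low} is modelled on the second order estimate of Aubin and Yau.
The function $A$ plays the role of the extremal polynomial of \cite{ACGT}.
That exceptional divisors can destabilize a compact surface was shown by Panov and Ross \cite{PR}.

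The obstruction is contained in Section 2, which can be read by itself.
Section 3 solves the Toda equation, and the metrics are built in Section 4.

\section{The area function of a K\"ahler class}
Symbols such as $O(r^a)$ always include the corresponding estimates $O(r^{a-j})$ for all derivatives of order $j$.
A complete K\"ahler surface is \emph{ALE} if in some chart at infinity its metric and complex structure differ from those of $\mathbf C^2/\Gamma$ by $O(r^{-\tau})$ for some $\tau>0$.
Here $\Gamma\subset U(2)$ is finite and acts freely on $S^3$.
We may always suppose $\tau<1$.
We freely use elliptic regularity as in \cite{GT}, and the weighted theory on ALE ends as in \cite{LM,B}.

Let $X$ be a smooth surface with an effective $\mathbf C^*$-action, of one of the following two types.

\vsp\noindent
\emph{Compact type.} $X$ is obtained from a ruled surface $\mathbf P(\mathscr L\oplus\mathscr O)$ over a compact Riemann surface $\Sigma$, with its fiberwise action, by successively blowing up fixed points.

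\smallskip\noindent
\emph{ALE type.} $\pi:X\ra\mathbf C^2/\Gamma$ is a resolution, isomorphic off the origin and not necessarily minimal. The scalar action (made effective) lifts to $X$ and has a fixed curve. We put $\Sigma=\mathbf P^1/\Gamma$.

\vsp
For the ALE type, unless otherwise stated, K\"ahler metrics are required to be asymptotic to the flat metric in the chart $\pi$.
Any assignment of positive areas to the exceptional curves is realized by such a metric.
Indeed the class is a positive combination of $\pi$-ample exceptional divisors, so it has a compactly supported representative which is positive near $\pi^{-1}(0)$.
One adds $i\partial\ol\partial F(r^2)$, where $(sF')'>0$, $F(s)$ is a large multiple of $s$ on a large ball, and $F'=1$ near infinity.

We begin by quoting two known results, which also fix the notation.

\begin{prop}\label{prop-OW}\cite{OW1,OW2}
(i) There is an invariant holomorphic map $X\ra\Sigma$ whose general fiber is the closure of an orbit. The limits of general orbits at $0\in\mathbf C$ form a section $E_0$. For the compact type the limits at $\infty$ form another section $E_\infty$.
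(ii) There is a finite set $P\subset \Sigma$ over which the fibers are reducible. The fiber over $p\in P$ is a chain $\sum_{j=1}^{n}k_{j}E_{p,j}$ starting from $E_0$, where $k_j$ is the order of the isotropy subgroup along $E_{p,j}$, and $k_1=1$.
(iii) If $w$ is a coordinate on $\Sigma$ centered at $p$, then near $E_{p,j}\cap E_{p,j+1}$ there are coordinates $(x,y)$ of weights $(k_{j+1},-k_j)$ with $w=x^{k_j}y^{k_{j+1}}$. These are all the isolated fixed points.
(iv) For the compact type $k_n=1$. For the ALE type $E_{p,n}$ is non-compact, and $k_n$ is the ramification order of $\mathbf P^1\ra\Sigma$ at $p$.
\end{prop}

Let $\xi$ be the generator of the circle action, of period $2\pi$, and let $t=e^{\ell+i\vartheta}$ be a meromorphic function of weight one.
For a coordinate $w=w_1+iw_2$ on $\Sigma$ we put $\Delta=\partial_1^2+\partial_2^2$ and $d^c_wf=\partial_1f\,dw_2-\partial_2f\,dw_1$, and we identify a 2-form on $\Sigma$ with its coefficient.
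For a family $\mu$ of area forms depending on a real parameter $z$, the 2-form
$$
T(\mu)=\Delta\log\mu+\mu_{zz}
$$
does not depend on the coordinate. The Toda equation is $T(\mu)=0$.

\begin{prop}\label{prop-LB}\cite{L1}
On the open set where $(w,t)$ are coordinates and $t\neq0$, the following holds.
(i) Let $\omega$ be an $S^1$-invariant K\"ahler form with $\iota_\xi\omega=-dz$, and regard $\ell$ as a function of $(w,z)$. Then $W:=\ell_z=|\xi|^{-2}$, and there is a family of area forms $\mu$ such that
\begin{equation}\label{ansatz}
\omega=dz\wedge(d\vartheta-d^c_w\ell)+W\mu,\qquad \Delta\ell+(\mu\ell_z)_z=0.
\end{equation}
(ii) Conversely, if $\mu>0$ and $W=\ell_z>0$ satisfy the second equation, then the first defines a K\"ahler form with moment map $z$.
(iii) Its scalar curvature is $-T(\mu)/(W\mu)$.
\end{prop}

The metric is $W(dz^2+\mu|dw|^2)+W^{-1}(d\vartheta-d^c_w\ell)^2$.
For any metric of this shape, K\"ahler or not, the Laplacian of an invariant function is
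\begin{equation}\label{lap}
\Delta_gf=\frac{\Delta f+(\mu f_z)_z}{W\mu}.
\end{equation}

Now fix a K\"ahler class, and normalize the moment map by $z=0$ on $E_0$.
Then $z$ ranges from $0$ to $L$, where $2\pi L$ is the area of a general fiber; $L=\infty$ for the ALE type.
It maps $E_{p,j}$ onto the interval from $z_{p,j-1}$ to $z_{p,j}$, where
$$
z_{p,j}=\frac1{2\pi}\sum_{i\le j}k_i\area(E_{p,i}).
$$
We call $\{p\}\times(0,L)$ an \emph{axis}, and $z_{p,1},\dots,z_{p,n-1}$ its \emph{critical levels}.
Put $k_p(z)=k_j$ for $z_{p,j-1}<z<z_{p,j}$, and define
\begin{equation}\label{defA}
\begin{split}
\chi(z)&=\chi(\Sigma)-\sum_{p\in P}\Big(1-\frac1{k_p(z)}\Big),\\
A(z)&=2\area(E_0)\,z+4\pi\int_0^z(z-y)\chi(y)\,dy.
\end{split}
\end{equation}
These depend only on the K\"ahler class. We call $A$ the \emph{area function}.

\begin{thm}\label{thm-main}
(i) A K\"ahler class on a surface of ALE type contains a scalar-flat K\"ahler metric if and only if $A(z)>0$ for all $z>0$.
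(ii) A K\"ahler class on a surface of compact type contains a scalar-flat K\"ahler metric if and only if $A(z)>0$ for $0<z<L$ and
\begin{equation}\label{futaki}
A(L)=0,\qquad A'(L)=-2\area(E_\infty).
\end{equation}
\end{thm}

\begin{rmk}{\rm
We will see that \eqref{futaki} is the vanishing of the total scalar curvature and of the Futaki invariant of $\xi$.
If $\Sigma$ has positive genus, then $A$ is concave, so positivity follows from \eqref{futaki}.
For the ALE type, positivity is automatic when $\chi(z)\ge0$ for all $z$.
If the scalar action lifts to a resolution but has no fixed curve, then the resolution is toric and all classes are realized \cite{CS,AS}.
Thus the problem is settled for all equivariant resolutions.
Compact rational surfaces on which $z$ has an isolated extremum are not treated here.}
\end{rmk}

To prove necessity we need to know that a scalar-flat metric is invariant.

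\begin{lemma}\label{lemma-inv}
(i) On an ALE K\"ahler surface, an exact real primitive $(1,1)$-form $h=O(r^{-\tau})$ vanishes.
(ii) A scalar-flat K\"ahler metric on a surface of ALE type is $S^1$-invariant.
\end{lemma}

\noindent
Proof.
The form $h=d\alpha$ is anti-self-dual, so $E(R):=\int_{r\le R}|h|^2=|\int_{r=R}\alpha\wedge d\alpha|$.
The last integral depends only on $d\alpha$.
On coexact 1-forms of the unit 3-sphere, the eigenvalues of $*d$ have absolute value at least 2.
Also, the tangential part of an anti-self-dual form carries half of its squared norm.
Hence $E\le(\frac14+o(1))RE'$.
Unless $E\equiv0$, this gives $E\ge R^{4-\tau}$ for large $R$, contrary to $E=O(R^{4-2\tau})$. This proves (i).

For (ii), the Lie derivative $h=\mathcal L_\xi\omega$ is exact and $O(r^{-\tau})$.
Solve the Poisson equation to find $v=O(r^{2-\tau})$ such that $i\partial\ol\partial v$ has the same trace as $h$.
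By (i), $h=i\partial\ol\partial v$.
The flow of $\xi$ preserves scalar-flatness, so $v$ satisfies the Lichnerowicz equation
$$
\operatorname{div}\big(\nabla\Delta_gv+2\operatorname{Ric}(\nabla v)\big)=0.
$$
This operator is asymptotic to the Euclidean bi-Laplacian, whose homogeneous solutions of degree in $(-1,2)$ are the linear functions, $1$ and $\log r$.
Linear functions occur only if $\Gamma$ is trivial, and then they are pluriharmonic on $X$.
Improving the rate of $v$ step by step, and subtracting a pluriharmonic function, we get $v=a\log r+O(r^{-\tau'})$ with $\tau'>0$.
The flux at infinity is a non-zero multiple of $a$, so $a=0$.
We can now integrate by parts, and find that $\nabla^{1,0}v$ is holomorphic.
It tends to zero at infinity, so it vanishes by the theorems of Hartogs and Liouville. Thus $h=0$.
\proofend

\vsp\noindent
Proof of the necessity in Theorem \ref{thm-main}.
For any invariant K\"ahler metric in the class put $a(z)=\int_\Sigma\mu>0$.
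At a non-critical level, $\mu$ is the area form of an orbifold metric with cone angles $2\pi/k_p(z)$.
So the Gauss--Bonnet formula gives
\begin{equation}\label{GB}
\int_\Sigma T(\mu)=a''-4\pi\chi=(a-A)''.
\end{equation}
By \eqref{lap}, $a$ and $a'$ are the integrals of the smooth functions $|\xi|^2$ and $\Delta_gz$ against the reduced symplectic form $W\mu$.
In equivariant Darboux coordinates one sees that the $r$-ball about an isolated fixed point contributes at most $Cr^2$ to the reduced area.
Hence $a$ is $C^1$ across the critical levels.
Near $E_0$ we have $|\xi|^2\sim2z$, so $a(0)=0$ and $a'(0)=2\area(E_0)$.
Likewise $a$ satisfies \eqref{futaki} for the compact type.

If the class contains a scalar-flat metric, it contains an invariant one.
This follows from Lemma \ref{lemma-inv} for the ALE type.
For the compact type it follows from Calabi's theorem \cite{C} that the connected isometry group is maximal compact in the connected automorphism group.
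For an invariant scalar-flat metric \eqref{GB} gives $A=a$, and the assertion follows.
\proofend

\vsp
For the compact type, \eqref{GB} also shows that the integral of $f(z)$ times the scalar curvature is $-2\pi\int_0^L f\,(a-A)''dz$.
Taking $f=1$ and $f=z$ gives the interpretation of \eqref{futaki} mentioned above.

We now give the example.
Blow up the origin of $\mathbf C^2$ and choose five points on the exceptional curve $E_0$.
At each of them blow up three times: first the point itself, obtaining $F_1$; then $E_0\cap F_1$, obtaining $F_2$; and then $F_1\cap F_2$, obtaining $F_3$.
Let $X$ be the resulting surface.

\begin{thm}\label{thm-no}
Let $0<\ve\le1/13$. Consider a K\"ahler class on $X$ in which $E_0$ and the five curves $F_2$ have area $2\pi\ve$, and the five curves $F_3$ have area $\pi$.
This class contains no ALE scalar-flat K\"ahler metric, for any chart at infinity.
\end{thm}

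\noindent
Proof.
Each reducible fiber is the chain $F_2+2F_3+F_1+(\text{a line})$.
So $\chi=2$ on $(0,\ve)$ and $\chi=-1/2$ on $(\ve,1+\ve)$. Therefore
$$
A(1+\ve)=4\pi\Big(3\ve+2\ve^2-\frac14\Big)<0.
$$
It remains to reduce an arbitrary chart $(y_1,y_2)$ to a holomorphic one (cf.\ \cite{HL}).
The group at infinity is trivial, and there are harmonic functions $f_i=y_i+O(r^{1-\tau})$.
They are pluriharmonic by Lemma \ref{lemma-inv} (i).
Since $X$ is simply connected, $f_i$ is the sum of a holomorphic and an antiholomorphic function.
The latter has sublinear growth, because $\ol\partial f_i=O(r^{-\tau})$, and so it is constant.
Thus $f=(f_1,f_2):X\ra\mathbf C^2$ is a proper holomorphic map of degree one.
It is therefore $\pi$ followed by an automorphism of $\mathbf C^2$, which we may suppose to fix the origin.
The construction of $X$ depends only on five tangent directions at the origin.
Hence $f$ also presents $X$ as a surface of the same kind, and the metric is asymptotic to the flat one in the chart $f$.
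This contradicts the necessity just proved.
\proofend

\section{Solutions of the Toda equation}
From now on we assume that $A$ satisfies the conditions of Theorem \ref{thm-main}.
Then $A\ge c\min(z,L-z)$. The letters $c,C$ denote positive constants, and $\asymp$ means that a ratio lies between two such constants.

Fix $z_*<L$ above all the critical levels. For the ALE type we take it so large that $A$ is increasing on $[z_*,\infty)$.
We use three area forms on $\Sigma$, each of total area 1.
The form $\nu_0$ is smooth and of constant curvature.
The form $\nu_\infty$ is $\nu_0$ for the compact type, and is induced by the Fubini--Study form for the ALE type.
Choose disjoint coordinate discs $D_p=\{|w|\le1\}$ about the points of $P$ in which $\nu_\infty$ is radial.
The form $\nu_*$ is smooth and positive off $P$, and is a constant multiple of $|w|^{2\beta_*-2}$ on each $D_p$. Here $\beta_*>0$ is smaller than all the numbers $1/k_j$.
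Note that above the critical levels
\begin{equation}\label{sep}
(A(z)+\alpha z+\beta)\,\nu_\infty\qquad(\alpha,\beta\in\mathbf R)
\end{equation}
solves the Toda equation wherever it is positive.

If $m(w,z)$ is a solution, so is $m_\lambda(w,z):=\lambda^2m(\lambda w,z)$ for $\lambda>0$.
At a critical level $z_j=z_{p,j}$, the flat metric of $\mathbf C^2$ gives the solution
\begin{equation}\label{flat}
m^\flat=\frac{|xy|^2}{|w|^2},\qquad w=x^{k_j}y^{k_{j+1}},\qquad 2(z-z_j)=k_{j+1}|x|^2-k_j|y|^2 .
\end{equation}
Differentiating at fixed $z$, we see that
\begin{equation}\label{mono}
\partial\log m^\flat_\lambda/\partial\log\lambda\ \text{ lies between $2/k_j$ and $2/k_{j+1}$}.
\end{equation}

The goal of this section is the following result.

\begin{prop}\label{prop-toda}
There is a smooth solution $\mu$ of $T(\mu)=0$ on $(\Sigma\setminus P)\times(0,L)$, with $\int_\Sigma\mu=A(z)$, which has the following properties.
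(i) Near a non-critical point of an axis, its pull-back under $x\mapsto w=x^{k_p(z)}$ is a smooth family of area forms.
(ii) $\mu/z$ extends smoothly and positively to $z=0$. For the compact type the same holds for $\mu/(L-z)$ at $z=L$.
(iii) At each critical point of an axis there are $\lambda,\gamma>0$ such that $\log(\mu/m^\flat_\lambda)=O(r^\gamma)$ on the flat $\mathbf C^2$ corresponding to $m^\flat_\lambda$.
(iv) For the ALE type, $\log(\mu/A\nu_\infty)=O(z^{-2})$ at infinity.
\end{prop}

We first describe the model along a reducible fiber. Put $s=\log|w|$.
We call a solution $m$ near a part of an axis \emph{admissible} if it is radial and integrable in $w$, the functions $(\log m)_s$ and $(\log m)_{ss}$ are bounded locally uniformly in $z$, and at non-critical levels they tend to $2/k_p(z)-2$ and $0$ as $w\ra0$.
The solutions \eqref{sep} and \eqref{flat} are admissible, and admissibility is preserved by $m\mapsto m_\lambda$.

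\begin{lemma}\label{lemma-joyce}
Let $p\in P$ and $k=k_n$. There is an admissible solution $m$ on $\mathbf C^*\times(0,\infty)$ with the following properties.
(i) $m\asymp z|w|^{2/k-2}$ on the set where $|w|\ge1$ or $z\ge z_*$.
(ii) $m\asymp z$ for $|w|\le1$ and small $z$. Moreover $m\asymp|w|^{2/k_p(z)-2}$ near the non-critical points of the axis, and $m\asymp m^\flat$ near the critical ones.
(iii) $|w|^2m/z\ra0$ as $w\ra0$, uniformly for $z\le z_*$.
\end{lemma}

\noindent
Proof.
We take the solution belonging to a Joyce metric \cite{J,CS}, written in Ward's form \cite{W}.
Put $k_0=0$, $\eta_0=0$ and $\eta_j=\eta_{j-1}+\area(E_{p,j})/2\pi$ for $0<j<n$.
On the half plane $\{(\rho,\eta):\rho>0\}$ let
$$
r_j=\sqrt{\rho^2+(\eta-\eta_j)^2},\qquad P_j=r_j+(\eta-\eta_j),\qquad Q_j=r_j-(\eta-\eta_j),
$$
so that $P_jQ_j=\rho^2$. Define
$$
|w|^2=\prod_{j=0}^{n-1}Q_j^{\,k_{j+1}-k_j},\qquad 2z=\sum_{j=0}^{n-1}(k_{j+1}-k_j)P_j,\qquad m=\frac{\rho^2}{|w|^2}.
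$$
Both $P_j$ and $\partial_\eta P_j=P_j/r_j$ decrease with $j$.
Summation by parts therefore gives $z\asymp P_0$ and $z_\eta\asymp P_0/r_0>0$.
In particular $(\rho,z)$ are global coordinates, ranging over $(0,\infty)^2$.
Differentiation gives $z_\eta=\rho s_\rho$ and $z_\rho=-\rho s_\eta$.
It follows that $s$ increases with $\rho$ at fixed $z$, and by the estimates below it ranges over all of $\mathbf R$.
So $(s,z)$ are global coordinates too.
In them the same relations read $(\log\rho)_s=\eta_z$ and $\rho\rho_z=-\eta_s$, which imply $T(m)=0$.
We also have
$$
\partial_s=\frac{z_\eta\,\rho\partial_\rho-z_\rho\,\rho\partial_\eta}{z_\eta^2+z_\rho^2},\qquad
(\log m)_s=\frac{2z_\eta}{z_\eta^2+z_\rho^2}-2 .
$$
The functions $z_\eta,z_\rho$ and their derivatives by $\rho\partial_\rho,\rho\partial_\eta$ are bounded.
As $\rho\ra0$ with $\eta_{j-1}<\eta<\eta_j$ (where $\eta_n=\infty$), we have $z_\eta\ra k_j$, and the others tend to zero.
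Hence $\eta_j$ corresponds to the level $z_{p,j}$, and the conditions on the derivatives of $\log m$ hold.

Since $\partial_\eta\log P_j=-\partial_\eta\log Q_j=1/r_j$, we have $Q_j\asymp Q_0$ outside any neighborhood of the segment $\{\rho=0,\ 0\le\eta\le\eta_{n-1}\}$.
There $|w|^2\asymp Q_0^k$ and $\rho^2=P_0Q_0\asymp z|w|^{2/k}$, which proves (i).
For $|w|\le1$ and small $z$ we have $|w|^2\asymp Q_0$, and near the $j$-th interval we have $|w|\asymp\rho^{k_j}$.
Near $(0,\eta_j)$ with $j\ge1$,
$$
|w|^2\asymp P_j^{k_j}Q_j^{k_{j+1}},\qquad 2(z-z_{p,j})=k_{j+1}\tilde P_j-k_jQ_j,
$$
where $|\tilde P_j-P_j|\le CP_jQ_j$.
Comparing with \eqref{flat} and using \eqref{mono}, we get $m\asymp m^\flat$.
This proves (ii), and also the integrability.
Finally $|w|^2m/z\asymp Q_0$ gives (iii).
\proofend

\vsp
The next estimate is the place where the positivity of $A$ will be used.

\begin{lemma}\label{lemma-low}
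Let $\mu,\mu_0$ be smooth families of area forms on $\Sigma\times[\ve,R]$ which agree at both ends and have the same total area $a(z)$. Suppose $T(\mu)-T(\mu_0)=\Delta h$ with $h$ smooth.
(i) There is a smooth function $\Phi$, vanishing at both ends, such that
\begin{equation}\label{pot}
\mu=\mu_0+\Delta\Phi,\qquad \log(\mu/\mu_0)+\Phi_{zz}=h .
\end{equation}
(ii) $\pm\Phi\le\min(z-\ve,R-z)\int_\ve^R\max_\Sigma(\mp h)_+\,dz$.
(iii) If $\mu_0\ge K^{-1}a\nu_0$, $T(\mu)\le K\nu_0$, $h\le K$, $|a''|\le K$ and $|\Phi|\le Ka$, then $\mu\ge c\,a\nu_0$, where $c$ depends only on $K$ and $\Sigma$.
\end{lemma}

\noindent
Proof.
Solve the first equation of \eqref{pot} on each slice, with mean value zero.
Then the second holds up to a function of $z$, which we remove by adding to $\Phi$ a function of $z$ vanishing at both ends.

For (ii), let $b$ solve $b''=-\max_\Sigma h_+-\kappa$ with zero boundary values, where $\kappa>0$.
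At an interior minimum of $\Phi+b$ we would have $\mu\ge\mu_0$, hence $\Phi_{zz}\le h$ and $(\Phi+b)_{zz}<0$.
So $\Phi\ge-b$. Letting $\kappa\ra0$ gives the lower bound, and the upper bound is similar.

For (iii) put $Y=\log(a\nu_0/\mu)$ and $\mathscr D=\mu^{-1}\Delta+\partial_z^2+2(a'/a)\partial_z$. Then
\begin{align*}
a\,\mathscr DY&=e^Y\,\frac{\Delta\log\nu_0-T(\mu)}{\nu_0}+aY_z^2+a''\ \ge\ -Ce^Y-C,\\
a\,\mathscr D\Big(\frac\Phi a\Big)&=1-\frac{\mu_0}\mu+\log\frac{\mu_0}\mu+h-\frac{a''\Phi}a\ \le\ C-\frac{e^Y}{2K}.
\end{align*}
So if $N=2K(C+1)$, then $Y$ is bounded above at an interior maximum of $Y-N\Phi/a$.
At the two ends $Y\le\log K$.
Since $|\Phi/a|\le K$, the function $Y$ is bounded above everywhere.
\proofend

\vsp
We will use Kato's inequality in the following form.
Let $\mu$ be a smooth family of area forms, and let $S$ be locally the minimum of finitely many such families. Then
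\begin{equation}\label{kato}
\frac{d^2}{dz^2}\int_\Sigma(\mu-S)_+\ \ge\ \int_{\{\mu>S\}}\big(T(\mu)-T(S)\big)
\end{equation}
as distributions, where $T(S)$ is computed almost everywhere.
Indeed, $\mu'=\min(\mu,S)$ and its logarithm are semiconcave, so the distribution $T(\mu')$ is at most its pointwise value.
One then integrates $T(\mu)-T(\mu')$ over $\Sigma$.
The same argument shows that
\begin{equation}\label{kato2}
\Delta v+(\mu v)_{zz}=0\quad\Longrightarrow\quad\int_\Sigma\mu\,(\pm v)_+\ \text{ is convex in } z.
\end{equation}

Next we smooth out the axes.
Take a smooth convex function $\theta$ with $\theta(s)=s$ for $s\ge0$, which is constant for $s\ll0$.
On $D_p$ put $s_\delta=\log\delta+\theta(s-\log\delta)$.
Then $\Delta s_\delta\ge0$ is supported in $|w|\le\delta$ and has integral $2\pi$.
For a form $m$ which is radial near $P$, let $m^\delta$ be obtained by substituting $s_\delta$ for $s$ in its coefficient.
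We renormalize $\nu_*^\delta$ and $\nu_\infty^\delta$ to have area 1.
Let $\beta_p^\delta(z)$ be a mollification of $1/k_p(z)$ at scale $\delta$, and put
$$
\sigma_\delta=\sum_{p\in P}(2\beta^\delta_p-2)\,\Delta s_\delta\ \le\ 0.
$$
Let $\ve$ be small and $z_*<R<L$.
Let $A_\delta$ be the function on $[\ve,R]$ which agrees with $A$ at both ends and satisfies $A_\delta''=4\pi\chi(\Sigma)+\int_\Sigma\sigma_\delta$.
It tends uniformly to $A$ as $\delta\ra0$.

\begin{lemma}\label{lemma-approx}
For $\delta$ sufficiently small, depending on $\ve$ and $R$, there is a smooth solution $\mu_\delta$ of $T(\mu_\delta)=\sigma_\delta$ on $\Sigma\times[\ve,R]$ with boundary values $A(\ve)\nu_0$ and $A(R)\nu^\delta_\infty$. It has total area $A_\delta$ and satisfies
$$
c\,A\,\nu_0\le\mu_\delta\le C(\ve,R)\,\nu_* ,
$$
where $c$ is independent of $\delta,\ve$ and $R$.
\end{lemma}

\noindent
Proof.
Take a smooth partition of unity $a_0(z)+a_*(z)+a_\infty(z)=1$.
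We require that $a_0$ be supported below all the critical levels and equal 1 near $0$, and that $a_\infty$ be supported above them and equal 1 for $z\ge z_*$. Put
$$
\mu_0=A_\delta\,(a_0\nu_0+a_*\nu_*^\delta+a_\infty\nu_\infty^\delta).
$$
This is positive, and $\mu_0\ge cA_\delta\nu_0$.
By the choice of $A_\delta$ we can solve $\Delta h=\sigma_\delta-T(\mu_0)$.

For fixed $\delta$ consider the equations $T(\mu)=T(\mu_0)+\kappa\Delta h$, $0\le\kappa\le1$, with the boundary values of $\mu_0$.
Any solution has total area $A_\delta$.
The linearization is injective by \eqref{kato2}, hence invertible.
An upper bound for $\mu$ follows from \eqref{kato} with $S=b(z)\nu_0$, where $b$ and $-b''$ are large.
A lower bound follows from Lemma \ref{lemma-low}.
The equation for $\log\mu$ is then uniformly elliptic and of divergence form, so the De Giorgi--Nash and Schauder estimates apply up to the boundary.
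Thus we reach $\kappa=1$, and obtain $\mu_\delta$.

We now make the bounds uniform.
Since $\beta_*\le\beta_p^\delta$, we have $T(b\nu_*^\delta)\le\sigma_\delta$ when $-b''$ is larger than a constant independent of $\delta$.
By \eqref{kato} this gives the upper bound.

For the lower bound put $U=\log\mu_0+h$, and normalize $h$ on each slice by
\begin{equation}\label{norm}
\int_\Sigma\big(U-\log(A_\delta\nu_\infty^\delta)\big)\,\nu_\infty^\delta=0 .
\end{equation}
We have $\Delta U=\sigma_\delta-(\mu_0)_{zz}$.
The forms $(\mu_0)_{zz}$, $\mu_0/A_\delta$ and $\nu^\delta_\infty$ are uniformly bounded in $L^q(\Sigma)$ for some $q>1$.
Hence, up to a uniformly bounded function, $U-\log(A_\delta\nu_0)$ equals $(2\beta_p^\delta-2)s_\delta$ on $D_p$ and zero outside the discs.
By the choice of the partition of unity, $h\le C$.

For $z\ge z_*$ the function $h$ is independent of $z$.
Write $\log\nu_\infty=(2/k_n-2)s+v_p(s)$ on $D_p$, where $v_p$ has a finite limit at $-\infty$. Then for $z\ge z_*$
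$$
\Delta\Big(h+\sum_p\big(v_p(s_\delta)-v_p(s)\big)\Big)=4\pi\chi(z_*)\,(\nu_\infty-\nu^\delta_\infty).
$$
So $h\ra0$ there uniformly as $\delta\ra0$.
For small $\delta$ we thus have $\int_\ve^R\max_\Sigma h_+\,dz\le C$, and Lemma \ref{lemma-low} (ii) gives $\Phi\ge-CA$.

On the other hand $\Phi_{zz}=U-\log\mu_\delta$.
By \eqref{norm} and Jensen's inequality, $\int_\Sigma\Phi\,\nu^\delta_\infty$ is a convex function of $z$, so it is non-positive.
Since $\Delta\Phi\ge-\mu_0$, Green's formula and the $L^q$ bounds give $\Phi\le CA$.
Now Lemma \ref{lemma-low} (iii) applies with a uniform $K$.
\proofend

\vsp
By a \emph{limit solution} over an interval of $z$ we mean a solution $\mu$ with $\int_\Sigma\mu=A$ which is, off the axes, a locally smooth limit of smooth solutions of $T(\mu_\delta)=\sigma_\delta$, where $\delta\ra0$ and the total areas tend to $A$.
On each slice the convergence then holds in $L^1$.

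\begin{lemma}\label{lemma-comp}
Let $\mu$ be a limit solution.
(i) Suppose that $S$ is locally the minimum of finitely many families $S_i$, where either $S_i$ is an admissible solution, or it is defined away from the axes and $T(S_i)\le0$. Then $\int_\Sigma(\mu-S)_+$ is convex in $z$.
(ii) Let $m$ be an admissible solution over a disc $D$ centered at $p$. If $\mu<m$ on $\partial D$ for $z$ in an interval, then $\int_D(\mu-m)_+$ is convex there. The same holds with $\mu$ and $m$ exchanged.
\end{lemma}

\noindent
Proof.
For an admissible solution $m$ we compute
$$
T(m^\delta)=(\log m)_s\,\Delta s_\delta+(\log m)_{ss}\,\big(|\nabla s_\delta|^2-e^{-2s_\delta}\big),
$$
with the derivatives evaluated at $s_\delta$.
Both $\Delta s_\delta$ and the last bracket are bounded by $C\delta^{-2}$ and supported in $|w|\le\delta$.
By dominated convergence $T(m^\delta)-\sigma_\delta\ra0$ in $L^1$, locally in $z$.
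Also $m^\delta\ra m$ in $L^1$ on each slice.
So (i) follows by applying \eqref{kato} to $\mu_\delta$ and $S^\delta$ and passing to the limit.
For (ii) the same argument applies, since the positive part vanishes near $\partial D$.
\proofend

\vsp
In particular, if one of these integrals tends to zero at both ends of an interval, it vanishes identically. We refer to this as \emph{comparison}.

\vsp\noindent
Proof of Proposition \ref{prop-toda}.
Letting $\delta\ra0$ in Lemma \ref{lemma-approx}, we obtain a limit solution $\mu$ over $[\ve,R]$ with boundary values $A(\ve)\nu_0$ and $A(R)\nu_\infty$.
It satisfies $\mu\ge cA\nu_0$.
We first find sharp bounds independent of $\ve$ and $R$.

Let $Z>z_*$ and put $S_0=Mz(2-z/Z)\nu_*$ for $z\le Z$.
For $M$ large, depending on $Z$, we have $T(S_0)\le0$ off the axes.
On $D_p$ take the solution $m_\lambda$ of Lemma \ref{lemma-joyce} with $\lambda^{2/k}=C_1M$.
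By (i) of that lemma we can choose $C_1$ so that $m_\lambda>S_0$ near $|w|=1$.
Since $\beta_*<1/k$, we can then choose $\delta_1$ so that $m_\lambda<S_0$ near $|w|=\delta_1$, provided $\lambda\delta_1\ge1$.
Neither $C_1$ nor $\delta_1$ depends on $M$ or $Z$.
Let $S_1$ be $m_\lambda$ for $|w|\le\delta_1$, $\min(m_\lambda,S_0)$ for $\delta_1\le|w|\le1$, and $S_0$ outside the discs.
Then $S_1\ge cMz\nu_0$ for small $z$, and
$$
C_2^{-1}Mz\,\nu_\infty\le S_1\le C_2Mz\,\nu_\infty\qquad(z_*\le z\le Z),
$$
with $C_2\ge1$ independent of $M$ and $Z$.

For the compact type we take $Z=L$ and $S=S_1$.
For the ALE type we take $Z=4C_2^2z_*$ and $S_2=(A+2C_2Mz_*)\nu_\infty$.
Then $S_2>S_1$ at $z_*$, and $S_2<S_1$ at $Z$ if $M$ is large.
Let $S$ be $S_1$ for $z\le z_*$, $\min(S_1,S_2)$ for $z_*\le z\le Z$, and $S_2$ for $z\ge Z$.
In both cases $S$ dominates the boundary values when $M$ is large, so comparison gives $\mu\le S$.

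Next we claim that $\mu\ge c\nu_\infty$ at $z=z_*$.
For the compact type this is already known.
For the ALE type, take $z'<z_*$ above the critical levels, and compare on $D_p\times(z',R)$ with the admissible solution $c(z-z')|w|^{2/k-2}$, for small $c$.
This proves the claim.
Lemma \ref{lemma-joyce} now shows that $m_\lambda<\mu$ on the boundary of $D_p\times[\ve,z_*]$ for a fixed small $\lambda$.
Hence $m_\lambda\le\mu$ inside. Altogether
\begin{equation}\label{sharp}
\mu\asymp m\ \text{ on } D_p,\qquad \mu\asymp z\nu_0\ \text{ outside the discs}\qquad(z\le z_*).
\end{equation}
For $z\ge z_*$ we compare with the solutions \eqref{sep}.
For the compact type this gives $\mu\asymp(L-z)\nu_0$.
For the ALE type it gives
\begin{equation}\label{end}
(A-A(z_*)+c)\,\nu_\infty\le\mu\le(A+C)\,\nu_\infty .
\end{equation}
Letting $\ve\ra0$ and $R\ra L$ and taking a diagonal sequence, we obtain a limit solution $\mu$ over $(0,L)$ with the same bounds.

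It remains to prove regularity.
In the coordinate $x$ of (i), $\log\mu$ is bounded by \eqref{sharp}, and it solves a uniformly elliptic equation of divergence form off a line.
A line has capacity zero, so $\log\mu$ is a weak solution across it, and hence smooth.
For (ii), write $\mu=ze^v$ and $z=|\zeta|^2/4$ with $\zeta\in\mathbf R^4$.
The equation becomes $\Delta v+\Delta_\zeta e^v=0$, and $v$ is bounded.
As before $v$ is smooth across $\zeta=0$.
Being radial in $\zeta$, it is a smooth function of $(w,z)$.
The end $z=L$ is treated in the same way.
Property (iv) follows from \eqref{end} and interior estimates after rescaling $z$.

For (iii), consider the boxes $B_r=\{|w|\le r^{k_j+k_{j+1}},\ |z-z_j|\le r^2\}$.
The dilations of $\mathbf C^2$ permute these boxes, and after rescaling the area forms they preserve the equation and each $m^\flat_\lambda$.
Let $[\lambda_-,\lambda_+]$ be the smallest interval such that $m^\flat_{\lambda_-}\le\mu\le m^\flat_{\lambda_+}$ on $\partial B_r$, and put $d(r)=\log(\lambda_+/\lambda_-)$.
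By \eqref{sharp} and \eqref{mono}, these intervals stay in a compact subset of $(0,\infty)$.
By comparison the same inequalities hold in $B_r$, so the intervals are nested.

The functions $\log(m^\flat_{\lambda_+}/\mu)$ and $\log(\mu/m^\flat_{\lambda_-})$ are non-negative on $B_r$, and their sum is at least $c\,d(r)$.
Each solves a linear equation $\Delta v+(bv)_{zz}=0$.
Near $\partial B_{r/2}$, after rescaling and in the charts of (i), these equations are uniformly elliptic with uniformly smooth coefficients.
By Harnack's inequality, one of the two functions is at least $c\,d(r)$ on the whole connected set $\partial B_{r/2}$.
So \eqref{mono} gives $d(r/2)\le(1-c)d(r)$.
The intervals therefore shrink to a point $\lambda$ at a rate $r^\gamma$.
Interior estimates for the same linear equations give the bounds on derivatives.
\proofend

\section{A construction of the scalar-flat metrics}
In this section we turn the solution $\mu$ of Proposition \ref{prop-toda} into a metric on $X$.
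By Proposition \ref{prop-LB}, what we need is a function $\ell$ with $\Delta\ell+(\mu\ell_z)_z=0$ and $\ell_z>0$, having the correct singularities.
We obtain it in three steps, all of them $S^1$-equivariant.

\vsp\noindent
$\bullet$ {\bf Step 1} (A reference metric).
Take an invariant K\"ahler metric $\hat g$ in the given class, with form $\hat\omega$ and data $\hat\ell,\hat W,\hat\mu$.
By cutting off the higher order terms of a potential, we may suppose that it has constant coefficients in the coordinates $(x,y)$ near each isolated fixed point.
We may further multiply it by any positive constant in a smaller neighborhood.
To do so, replace $r^2$ in the potential by $F(r^2)$, where $(sF')'>0$ and $F'$ passes from that constant to 1.
So we can arrange that $\hat\mu=m^\flat_\lambda$ near the point, with $\lambda$ as in Proposition \ref{prop-toda} (iii).

Using the moment map of $\hat g$, we regard $\psi=\log(\mu/\hat\mu)$ as a function on $X$.
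By Proposition \ref{prop-toda} it is smooth except at the isolated fixed points, where it is $O(r^\gamma)$.
For the ALE type it is $O(r^{-\tau})$ at infinity, because the flat cone corresponds to the solution $2\pi\chi(z_*)z^2\nu_\infty$.
Let $\tilde g$ be obtained from $\hat g$ by replacing $\hat\mu$ with $\mu$.
This metric is H\"older continuous, and smooth off the isolated fixed points.

\vsp\noindent
$\bullet$ {\bf Step 2} (The linear equation).
We put $\ell=\hat\ell+f$. By \eqref{lap}, the equation for $\ell$ is
$$
\Delta_{\tilde g}f=-H,\qquad H=\frac{\big((\mu-\hat\mu)\hat W\big)_z}{\hat W\mu}
=\operatorname{div}_{\tilde g}\Big((1-e^{-\psi})\frac{\nabla z}{|\xi|^2}\Big).
$$
The first expression for $H$ shows that it extends smoothly over the fixed curves.
The second shows that it is smooth off the fixed set, $O(r^{\gamma-2})$ at the isolated fixed points, and $O(r^{-\tau-2})$ at infinity.

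For the ALE type there is thus a unique solution $f=O(r^{-\tau})$.
For the compact type, $\int_XH$ is $2\pi$ times the difference of the limits of $\int_\Sigma(\mu-\hat\mu)\hat W$ at $z=L$ and $z=0$.
These limits are $-A'(L)/2-\area(E_\infty)$ and $A'(0)/2-\area(E_0)$, and both vanish by \eqref{futaki} and \eqref{defA}.
So a solution exists in this case too.
It is invariant, and smooth off the isolated fixed points.
Since $H$ is locally in $L^q$ for some $q>2$, the function $f$ is H\"older continuous.
After decreasing $\gamma$, rescaled Schauder estimates give $f=\text{const}+O(r^\gamma)$ at the isolated fixed points.

\vsp\noindent
$\bullet$ {\bf Step 3} (Positivity, and a change of coordinates).
Put $W=\ell_z$. The function
$$
W/\hat W=1+\hat g(\nabla z,\nabla f)
$$
is continuous on $X$, equals 1 on the fixed set, and tends to 1 at infinity.
Differentiating the equation for $\ell$ gives $\Delta W+(\mu W)_{zz}=0$.
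By continuity this also holds across the axes, in the charts of Proposition \ref{prop-toda} (i).
The function $(-W)_+$ has compact support away from the fixed set, so \eqref{kato2} shows that it vanishes.
The strong maximum principle then gives $W>0$.

Define $\Psi:X\ra X$ by $\Psi(x)=e^{f(x)}\cdot x$, using the $\mathbf C^*$-action.
Since $f$ is bounded and $W/\hat W>0$, this map is a homeomorphism, and a diffeomorphism off the isolated fixed points.
It preserves $w$ and $\vartheta$, and pulls back $\log|t|$ to $\ell$.
Let $\omega$ be the form given by \eqref{ansatz} for the pair $(\mu,\ell)$. Then
\begin{equation}\label{final}
\Psi^*\omega=\hat\omega-dz\wedge d^c_wf+(W\mu-\hat W\hat\mu).
\end{equation}

\vsp
The following result completes the proof of Theorem \ref{thm-main}.

\begin{thm}\label{thm-constr}
The form $\omega$ extends to a smooth scalar-flat K\"ahler form on $X$ in the given class. For the ALE type it is asymptotic to the flat K\"ahler form in the chart $\pi$.
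\end{thm}

\noindent
Proof.
By Proposition \ref{prop-LB}, $\omega$ is scalar-flat K\"ahler on a dense open set.
Off the fixed set, $d^c_wf$ and $\hat W\hat\mu$ are the components of $d^cf$ and $\hat\omega$ orthogonal to the $\mathbf C^*$-orbits.
Moreover $W\mu=(W/\hat W)e^\psi\,\hat W\hat\mu$.
So \eqref{final} is smooth and non-degenerate there.
The same is true along the fixed curves, since $f$ and $W\mu>0$ are smooth in $(w,z)$ near them.

Near an isolated fixed point, $\Psi$ is a linear map plus $O(r^{1+\gamma})$, and $\Psi^*\omega=\hat\omega+O(r^\gamma)$.
Hence $\omega$ is positive and H\"older continuous, and has a local potential of class $C^{2,\gamma}$.
The logarithm of its determinant is bounded, and harmonic for $\omega$ off the point.
So it is harmonic across the point, and of class $C^{2,\gamma}$.
Applying Schauder theory alternately to the Monge--Amp\`ere equation and to this Laplace equation, we find that $\omega$ is smooth.
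For the ALE type, $f$ and $\psi$ are $O(r^{-\tau})$, and \eqref{final} gives the required asymptotics.

Finally, the moment maps of $\omega$ and $\hat\omega$ take the same values on the fixed set.
So the compact curves in the fibers have the prescribed areas.
The area of $E_0$ is $\lim_{z\ra0}\int_\Sigma W\mu=A'(0)/2$, which is also the prescribed one.
These curves generate $H_2(X,\mathbf R)$.
\proofend

\begin{rmk}{\rm
For rational surfaces the positivity in Theorem \ref{thm-main} (ii) does not follow from \eqref{futaki}.
On each of five fibers of $\mathbf P^1\times\mathbf P^1$, blow up the two fixed points and then the two resulting nodes.
This gives chains with multiplicities $1,2,1,2,1$.
Give their components the areas $2\pi\ve,\pi,4\pi/5,\pi,2\pi\ve$, and give $E_0$ the area $2\pi(1/10-2\ve)$.
By symmetry $E_\infty$ has the same area.
The invariant curves generate the cone of curves, so this is a K\"ahler class for small $\ve$.
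We have $A'(L/2)=0$, so \eqref{futaki} holds by symmetry.
But $A(L/2)\ra-19\pi/25$ as $\ve\ra0$.}
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AS} M. Abreu and R. Sena-Dias, \emph{Scalar-flat K\"ahler metrics on non-compact symplectic toric 4-manifolds}, Ann. Global Anal. Geom. 41 (2012).

\bibitem{ACGT} V. Apostolov, D. Calderbank, P. Gauduchon and C. T{\o}nnesen-Friedman, \emph{Hamiltonian 2-forms in K\"ahler geometry, III}, Invent. Math. 173 (2008).

\bibitem{B} R. Bartnik, \emph{The mass of an asymptotically flat manifold}, Comm. Pure Appl. Math. 39 (1986).

\bibitem{BJ} S. Boucksom and M. Jonsson, \emph{On the Yau--Tian--Donaldson conjecture}, preprint (2025).

\bibitem{C} E. Calabi, \emph{Extremal K\"ahler metrics II}, in: Differential geometry and complex analysis, Springer, 1985.

\bibitem{CS} D. Calderbank and M. Singer, \emph{Einstein metrics and complex singularities}, Invent. Math. 156 (2004).

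\bibitem{CC} X. Chen and J. Cheng, \emph{On the constant scalar curvature K\"ahler metrics (II)}, J. Amer. Math. Soc. 34 (2021).

\bibitem{DZ} T. Darvas and K. Zhang, \emph{A YTD correspondence for constant scalar curvature metrics}, preprint (2025).

\bibitem{GT} D. Gilbarg and N. Trudinger, \emph{Elliptic partial differential equations of second order}, 2nd ed., Springer, 1983.

\bibitem{HV} J. Han and J. Viaclovsky, \emph{Existence and compactness theory for ALE scalar-flat K\"ahler surfaces}, Forum Math. Sigma 8 (2020); arXiv:1901.05611.

\bibitem{HL} H.-J. Hein and C. LeBrun, \emph{Mass in K\"ahler geometry}, Comm. Math. Phys. 347 (2016).

\bibitem{H} N. Honda, \emph{On a construction of the twistor spaces of Joyce metrics, II}, arXiv:math/0604306.

\bibitem{J} D. Joyce, \emph{Explicit construction of self-dual 4-manifolds}, Duke Math. J. 77 (1995).

\bibitem{KLP} J. Kim, C. LeBrun and M. Pontecorvo, \emph{Scalar-flat K\"ahler surfaces of all genera}, J. Reine Angew. Math. 486 (1997).

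\bibitem{K} P. Kronheimer, \emph{The construction of ALE spaces as hyper-K\"ahler quotients}, J. Differential Geom. 29 (1989).

\bibitem{L1} C. LeBrun, \emph{Explicit self-dual metrics on $\mathbf{CP}_2\#\cdots\#\mathbf{CP}_2$}, J. Differential Geom. 34 (1991).

\bibitem{L2} C. LeBrun, \emph{Scalar-flat K\"ahler metrics on blown-up ruled surfaces}, J. Reine Angew. Math. 420 (1991).

\bibitem{LS} C. LeBrun and M. Singer, \emph{Existence and deformation theory for scalar-flat K\"ahler metrics on compact complex surfaces}, Invent. Math. 112 (1993).

\bibitem{LL} M. Li and H. Liu, \emph{Poincar\'e--Einstein 4-manifolds with conformally K\"ahler geometry}, preprint (2025).

\bibitem{LV} M. Lock and J. Viaclovsky, \emph{A sm\"org\r{a}sbord of scalar-flat K\"ahler ALE surfaces}, J. Reine Angew. Math. 746 (2019); arXiv:1410.6461.

\bibitem{LM} R. Lockhart and R. McOwen, \emph{Elliptic differential operators on noncompact manifolds}, Ann. Scuola Norm. Sup. Pisa 12 (1985).

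\bibitem{OW1} P. Orlik and P. Wagreich, \emph{Isolated singularities of algebraic surfaces with $\mathbf C^*$ action}, Ann. of Math. 93 (1971).

\bibitem{OW2} P. Orlik and P. Wagreich, \emph{Algebraic surfaces with $k^*$-action}, Acta Math. 138 (1977).

\bibitem{PR} D. Panov and J. Ross, \emph{Slope stability and exceptional divisors of high genus}, Math. Ann. 343 (2009).

\bibitem{RS} Y. Rollin and M. Singer, \emph{Non-minimal scalar-flat K\"ahler surfaces and parabolic stability}, Invent. Math. 162 (2005).

\bibitem{W} R. Ward, \emph{Einstein--Weyl spaces and $SU(\infty)$ Toda fields}, Classical Quantum Gravity 7 (1990).

\bibitem{Y} Q. Yao, \emph{Uniqueness of scalar-flat ALE K\"ahler metrics}, arXiv:2611.03736.

\end{thebibliography}

\end{document}
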